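\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{An inverse problem for an elastic model describing the propagation of seismic waves in time-dependent media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
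Elastic waves travel at several speeds, in media whose parameters may vary in time. We prove that a density and two Lam\'e parameters, which depend smoothly on space and time, are determined by the map from the initial data to the displacement in an arbitrarily small open set. Uniqueness holds exactly at the points from which a pressure wave reaches this set before the measurement ends. No convexity, nontrapping, smallness or analyticity is assumed. Under a generic algebraic condition, the same is true for the density and the 21 stiffness coefficients of a fully anisotropic medium which is known near the initial time. For media initially at rest, we deduce uniqueness from the Dirichlet-to-Neumann map. The proof rests on a Carleman estimate and on a rank condition along the fronts of first arrival.
\end{abstract}

\section{Introduction}

A rock which is heated, loaded or filled with fluid changes its elastic properties, and seismic surveys are repeated in order to follow these changes. In modulated metamaterials, the density and the stiffness are even made to vary on the time scale of the wave. In both situations, one wishes to recover parameters that depend on time as well as on position from waves recorded outside.

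\vskip .3cm
We consider in $\R\times\R^3$ the system of linear elasticity
\begin{equation}\label{eq:model}
\rho\,\partial_tu=\pi,\qquad \partial_t\pi-\dv(C\nabla u)=F,\qquad (C\nabla u)_{ij}=C_{ijab}\,\partial_bu_a ,
\end{equation}
whose variables are listed in Table~\ref{tab}. Repeated indices are summed. We write $q=(t,x)$, and denote by $\nabla$ the gradient in $x$ and by $\partial$ the gradient in $(t,x)$.

\begin{table}[h]
\centering
\begin{tabular}{rlrl}
\hline
$u$ & displacement & $\pi$ & momentum\\
$\rho$ & density & $C$ & stiffness tensor\\
$\lambda,\mu$ & Lam\'e parameters & $F$ & body force\\
\hline
\end{tabular}
\caption{Variables and parameters of the model}\label{tab}
\end{table}

A \emph{medium} is a pair $m=(\rho,C)$ of smooth real functions of $(t,x)$, with $C_{ijab}=C_{jiab}=C_{abij}$, which satisfies two conditions. First, $\rho$ and the quadratic form $C$ on symmetric matrices are bounded above and below by positive constants. Second, the largest eigenvalue of the Christoffel matrix $\Gamma(k)=(C_{ijab}k_jk_b)_{i,a}$ is simple for every $k\in\R^3\setminus\{0\}$. The two other eigenvalues may cross. The second condition follows from the first when the medium is \emph{isotropic}, that is, when
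$$C_{ijab}=\lambda\delta_{ij}\delta_{ab}+\mu(\delta_{ia}\delta_{jb}+\delta_{ib}\delta_{ja}).$$
Given a nonempty open set $\omega\subset\R^3$ and $0<T\le\infty$, we define the observation operator
$$\mathcal O:\ (u_0,\pi_0)\in C_0^\infty(\R^3)^6\ \longmapsto\ u|_{(0,T)\times\omega},$$
where $u$ solves \eqref{eq:model} with $F=0$ and $(u,\pi)=(u_0,\pi_0)$ at $t=0$. Our purpose is to determine $m$ from $\mathcal O$, or from the Dirichlet-to-Neumann map of a bounded domain.

\vskip .3cm
For time-independent isotropic media, uniqueness from dynamic boundary data was obtained under geometric conditions on the rays in \cite{Ra1,Ra2,SUV,Zh}, and from finitely many experiments under a pseudoconvexity condition in \cite{IIY}. The static problem for $\lambda$ and $\mu$ was recently solved in \cite{OAI}. For time-independent anisotropic media we refer to \cite{CNO,HILV,LMOSZ}. Time-dependent leading coefficients have been studied for the scalar wave equation, under the name of Lorentzian Calder\'on problem. The known results cover coefficients analytic in time \cite{Es}, conformal factors under curvature bounds \cite{AFO}, the rigidity of the Minkowski metric \cite{ORS1}, and semiglobal uniqueness \cite{ORS2}; see also \cite{FO} for stability. We know of no uniqueness theorem for the time-dependent leading coefficients of a linear system with several wave speeds. Such a system brings a new difficulty: a slow wave is always preceded by a faster one, so that it cannot be isolated by its support.

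\vskip .3cm
We prove uniqueness for all isotropic media, and for fully anisotropic media under a generic algebraic condition, in the largest region allowed by the finite speed of propagation. The rays may focus or be trapped. The precise statements are Theorem~\ref{th:main} and Corollary~\ref{cor:DN}.

We follow the scheme used by Bonnetier, Triki and Xue \cite{BTX} for the electroseismic system, which goes back to Bukhgeim and Klibanov \cite{BK}. A Carleman estimate bounds the difference of two states by the difference of the parameters. Conversely, a rank condition on finitely many experiments bounds the gradient of the latter difference by traces of the former, and a first order Carleman estimate absorbs the remaining terms. In \cite{BTX} the traces are taken at $t=0$. We take them on the fronts of first arrival, which sweep space-time. Only the fastest wave is used, and the slow parameters are read from its polarization and its amplitudes.

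Several ingredients have earlier sources. The Bukhgeim--Klibanov method was carried to characteristic surfaces in \cite{RS}, and to families of delayed waves in \cite{KRS,ORS1}. The smooth continuation of a wave across its front appears in \cite{ORS3}. Earliest arrival times are used in \cite{KLU}, and the amplitudes of pressure waves in \cite{Ra2}. The idea that one polarization determines the others when the slowness surface is irreducible is due to \cite{HILV}.

\vskip .3cm
In Section~\ref{sec:forward} we construct waves with a smooth front. Section~\ref{sec:carleman} contains a Carleman estimate for \eqref{eq:model}. In Section~\ref{sec:inverse} we state and prove the uniqueness results.

\section{Existence of waves with a smooth front}\label{sec:forward}

We begin with some notation. For vectors $k,k'$, let $C(k,k')$ be the matrix $(C_{ijab}k_jk'_b)_{i,a}$. For covectors $\xi=(\xi_0,\xi')$ and $\eta=(\eta_0,\eta')$, we set
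$$m(\eta,\xi)=m^{\alpha\beta}\eta_\alpha\xi_\beta=\rho\,\eta_0\xi_0I-C(\eta',\xi'),\qquad p(\xi)=m(\xi,\xi),$$
$$\dot p(\xi)[\eta]=m(\xi,\eta)+m(\eta,\xi),\qquad \dot\Gamma(k)[k']=C(k,k')+C(k',k).$$
Greek indices run from $0$ to $3$, and \eqref{eq:model} reads $Pu:=\partial_\alpha(m^{\alpha\beta}\partial_\beta u)=F$. The Cauchy data of $u$ are $(u,\pi)$. The letter $C_0$ stands for positive constants.

Let $\rho H(q,k)^2$, with $H\ge0$, be the largest eigenvalue of $\Gamma(k)$. The function $H^2$ is smooth for $k\neq0$. It is strongly convex in $k$, as a maximum of uniformly positive quadratic forms. A Lipschitz curve $t\mapsto(t,x(t))$ is \emph{causal} if $k\cdot\dot x\le H(t,x,k)$ for all $k$. A \emph{ray} is the projection of a trajectory of the Hamiltonian $H$. It is determined by its position and velocity at one time.

The system is symmetric hyperbolic in the momentum and the strain. Hence the Cauchy problem is well posed in the energy space $H^1\times L^2$, and smooth data give smooth solutions. We use the precise form of the finite speed of propagation \cite{JMR}. Let $J$ be the union of the causal curves from $\{t=t_*\}$ to a point $q$. If a solution of finite energy satisfies $Pu=0$ near $J$, and its Cauchy data vanish near $J\cap\{t=t_*\}$, then $u=0$ near $q$. The same holds with time reversed. For $F\in L^2$ with compact support, we denote by $G^-F$ and $G^+F$ the solutions of $Pu=F$ which vanish for $t\gg0$ and for $t\ll0$ respectively.

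\begin{definition}
The \emph{arrival time} $\T(q;y)$ is the smallest $s$ such that a causal curve joins $q$ to $(s,y)$. Such a curve is called \emph{fastest}. A point $y\ne x$ is \emph{regular} for $q=(t,x)$ if $\T$ is smooth near $(q,y)$.
\end{definition}

The minimum is attained by compactness, and $\T(\cdot\,;y)$ is nondecreasing along causal curves. If a fixed path is followed at maximal speed, the time solves a scalar differential equation with a locally bi-Lipschitz flow. Therefore $\T$ is locally Lipschitz, and $\partial_t\T$ is locally bounded below by a positive constant. In particular, every part of a fastest curve is fastest.

Where $S=\T(\cdot\,;y)$ is smooth, it is nondecreasing along causal curves and constant along fastest ones. It follows that
\begin{equation}\label{eq:eik}
\partial_tS=H(q,\nabla S)>0,
\end{equation}
and that the fastest curves are tangent to $L=\partial_t-\partial_kH(q,\nabla S)\cdot\nabla$.

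We recall two properties of achronal null geodesics. They are proved in \cite[Chapter 10]{ON} for Lorentzian metrics, which covers isotropic media, and in \cite{AJ,JS,Mi} for smooth strongly convex cones.

\begin{lemma}\label{lem:rays}
A fastest curve is a ray. Let $q_1$ and $q_2=(t_2,y)$ be two distinct points on it, in this order, which are not its two endpoints. Then they are not conjugate. In other words, the position at time $t$ of the ray issued from $q_1$ in the direction $\vartheta\in\mathbb S^2$ is a local diffeomorphism of $(t,\vartheta)$ near the values which give $q_2$.
\end{lemma}

\begin{lemma}\label{lem:regular}
In the situation of Lemma~\ref{lem:rays}, $y$ is regular for $q_1$. When $y'$ runs over a small neighborhood of $y$, the directions of $\nabla\T(q_1;y')$ fill an open subset of $\mathbb S^2$.
\end{lemma}

\begin{proof}
Any fastest curve from $q_1$ to $y$ can replace the corresponding part of the given ray. The result is fastest, hence a ray, and it shares a segment with the given ray. So the fastest curve from $q_1$ to $y$ is unique. By compactness, for $(q',y')$ near $(q_1,y)$ the fastest rays have nearly the same direction and arrival time as this one. By the implicit function theorem, these are smooth functions of $(q',y')$, and the direction is a submersion in $y'$. Finally, the velocity $-\partial_kH(\nabla\T)$ determines the direction of $\nabla\T$ diffeomorphically.
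\end{proof}

For any smooth function $S$, any amplitude $A$ and any profile $f$, we have
\begin{gather}
P\big(A\,f(s-S)\big)=f''\,p(dS)A-f'\,\mathcal LA+f\,PA,\label{eq:prog}\\
\mathcal LA=\dot p(dS)[\partial]A+(\partial_\alpha m^{\alpha\beta})\,\partial_\beta S\,A+m^{\alpha\beta}\,\partial_\alpha\partial_\beta S\,A.\notag
\end{gather}
In particular, if $V=(s-S)A$ and $dS\ne0$, then
\begin{equation}\label{eq:jump}
P(V\one_{S<s})=\one_{S<s}\,PV+p(dS)A\,\delta(s-S).
\end{equation}

\begin{theorem}\label{th:front}
Let $y\in\omega$ be regular for $q_0=(t_0,x_0)$, with $t_0\ge0$. Set $S=\T(\cdot\,;y)$ and assume that $s_0=S(q_0)<T$. Let $t_*\le t_0$ be close to $t_0$. Then there are $t_1>t_0$, forces $F^s\in L^2$ for $s$ near $s_0$, and a smooth function $W^s(q)$ of $(s,q)$, compactly supported in $x$, with the following properties.
\begin{enumerate}
\item[(a)] The support of $F^s$ is a compact subset of $[t_1,T)\times\omega$. Each of its points is joined to $(s,y)$ by a causal curve contained in $\R\times\omega$.
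\item[(b)] For $t_*\le t<t_1$ we have $G^-F^s=W^s\one_{S<s}$, and $W^s=0$ where $S=s$. Moreover $\partial_sW^{s_0}(q_0)\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\gamma$ be the fastest ray from $q_0$ to $y$, extended back to $t_*$ as an integral curve of $L$. Choose $t_0<t_1<t_2<s_0$ such that $\gamma$ lies in $\R\times\omega$ from time $t_1$ on. By Lemma~\ref{lem:regular}, $S$ is smooth in a thin tube $N$ of integral curves of $L$ around $\gamma([t_*,t_2])$. These curves are fastest rays. If $N$ is thin enough, they stay in $\R\times\omega$ from time $t_1$ until they reach $y$.

In $N$ the kernel of the symmetric matrix $p(dS)$ is spanned by a smooth unit vector $e$. We solve
$$A_0=0,\qquad p(dS)A_1=0,\qquad p(dS)A_{n+1}=\mathcal LA_n-PA_{n-1}\quad(n\ge1).$$
Each equation determines the part of $A_{n+1}$ orthogonal to $e$, provided that its right side is orthogonal to $e$. Since $e\cdot\dot p(dS)[\partial]e=2\rho\,\partial_tS\,L$, this proviso is a linear differential equation for $e\cdot A_n$ along the rays. We take initial values supported in a fixed compact part of the base of $N$, with $A_1(q_0)\neq0$.

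By Borel's lemma, there is a smooth function $V^s$, with the same lateral support, whose Taylor series at $s=S$ is $\sum A_n(s-S)^n/n!$. By \eqref{eq:prog}, $PV^s$ vanishes to infinite order at $s=S$. Let $\chi(t)$ be smooth, equal to $1$ for $t\le t_1$ and to $0$ for $t\ge t_2$. By \eqref{eq:jump}, for $t\ge t_*$,
$$P(\chi V^s\one_{S<s})=F^s+R^s,\qquad F^s=\one_{S<s}[P,\chi]V^s,\qquad R^s=\one_{S<s}\,\chi PV^s .$$
Property (a) holds by the choice of $N$. The function $R^s$ is smooth in $(s,q)$ and supported in $\{S\le s\}$. Since $S$ is nondecreasing along all causal curves, the same is true for $G^-R^s$. Thus (b) holds with $W^s=V^s-G^-R^s$.
\end{proof}

\section{A Carleman estimate for the elastic model}\label{sec:carleman}

Let $q_0\in\{t\ge0\}$, and let $\varphi$ be a smooth function such that
\begin{equation}\label{eq:weight}
-\partial_t\varphi>H(q,\nabla\varphi),\qquad \nabla\varphi\neq0\qquad\text{at }q_0 .
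\end{equation}
We set $\|f\|_\tau^2=\int_{t\ge0}e^{2\tau\varphi}|f|^2$. In this section, all functions are smooth and supported in a small neighborhood of $q_0$, and $\tau$ is large.

\begin{lemma}\label{lem:first}
We have $\tau\|f\|_\tau\le C_0\|\nabla f\|_\tau$. If $f=0$ at $t=0$, then also $\tau\|f\|_\tau\le C_0\|\partial_tf\|_\tau$.
\end{lemma}

\begin{proof}
Let $X$ be $\partial_t$, or a constant spatial vector field with $X\varphi(q_0)\ne0$. We integrate $X(e^{2\tau\varphi}|f|^2)$ and use the Cauchy--Schwarz inequality.
\end{proof}

The next estimate involves no time derivative of $f$. This matters, because we shall not control the time derivative of the difference of the densities.

\begin{theorem}\label{th:carleman}
If $z$ and $\pi$ vanish at $t=0$ and satisfy
$$\rho\,\partial_tz=\pi+f,\qquad \partial_t\pi=\dv(C\nabla z)+g,$$
then
$$\tau\big(\|z\|_\tau+\|\partial z\|_\tau\big)\le C_0\big(\|\nabla f\|_\tau+\|g\|_\tau\big).$$
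\end{theorem}

\begin{proof}
Set $\sigma=C\nabla z$ and $E=\frac12(|\pi|^2/\rho+\sigma:\nabla z)$. Then
$$\partial_tE=\dv(\sigma\pi/\rho)+\pi\cdot g/\rho+\sigma:\nabla(f/\rho)+O(E).$$
The Cauchy--Schwarz inequality for the form $C$ gives $|k\cdot\sigma\pi/\rho|\le H(q,k)E$. We multiply the identity by $e^{2\tau\varphi}$ and integrate by parts. By \eqref{eq:weight} and Lemma~\ref{lem:first},
$$\tau\|E^{1/2}\|_\tau\le C_0\big(\|\nabla f\|_\tau+\|g\|_\tau\big).$$
Lemma~\ref{lem:first} also yields
$$\tau^2\|z\|_\tau\le C_0\tau\|\partial_tz\|_\tau\le C_0\big(\tau\|\pi\|_\tau+\|\nabla f\|_\tau\big).$$
Korn's inequality for $e^{\tau\varphi}z$ gives $\|\nabla z\|_\tau\le C_0(\|E^{1/2}\|_\tau+\tau\|z\|_\tau)$, which ends the proof.
\end{proof}

\section{The inverse problem}\label{sec:inverse}

We call a stiffness tensor \emph{nondegenerate} if the polynomial $\det(\xi_0^2I-\Gamma(\xi'))$ is irreducible over $\mathbb C$, and if $\Gamma(k)$ is not a scalar matrix for any $k\in\mathbb C^3\setminus\{0\}$. Given two media $m_1$ and $m_2$, we index by $j=1,2$ the objects attached to them, and we set
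$$Q_T=\{q:\ t\ge0,\ \T_1(q;y)<T\text{ for some }y\in\omega\}.$$

\begin{theorem}\label{th:main}
Let $m_1$ and $m_2$ be two media which coincide in $\R\times\omega$. Assume that one of the following holds.
\begin{enumerate}
\item[(i)] Both media are isotropic.
\item[(ii)] The media coincide near $\{t=0\}$, and $C_1$ is nondegenerate at each point of $Q_T$.
\end{enumerate}
Then $\mathcal O_1=\mathcal O_2$ if and only if $m_1=m_2$ in $Q_T$. In particular, if $T=\infty$ and $\mathcal O_1=\mathcal O_2$, then $m_1=m_2$ in $[0,\infty)\times\R^3$.
\end{theorem}

Let $\Omega$ be a bounded smooth domain. Its Dirichlet-to-Neumann map $\Lambda$ sends $u|_{\partial\Omega}$ to the traction $(C\nabla u)n|_{\partial\Omega}$. Here $u$ is smooth, solves $Pu=0$ in $(-\infty,T)\times\Omega$, and vanishes for $t\ll0$.

\begin{corollary}\label{cor:DN}
Let $m_1,m_2$ be as in Theorem~\ref{th:main}, with $\omega=\R^3\setminus\overline\Omega$. Assume that for $t\le0$ both equal the same time-independent medium, which is either isotropic or real analytic. If $\Lambda_1=\Lambda_2$, then $m_1=m_2$ in $Q_T$.
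\end{corollary}

\begin{remark}
Nondegenerate tensors are generic. Irreducibility holds outside a proper algebraic set by \cite{HILV}. For $k\in\mathbb C^3\setminus\{0\}$, the map $e\mapsto e\otimes k+k\otimes e$ is injective, so that $C\mapsto\Gamma(k)$ is onto the symmetric matrices. Hence $\Gamma(k)$ is scalar on a subspace of codimension 5. As $k$ runs over the projective plane, these subspaces fill an algebraic set of codimension at least 3.
\end{remark}

\begin{remark}
The set $Q_T$ is defined by the fastest speed. The shear modulus is therefore determined even at points from which no shear wave reaches $\omega$ before time $T$.
\end{remark}

The ``if'' part of the theorem follows from the finite speed of propagation. We divide the proof of the converse into four steps. We write $h=m_1-m_2=(r,D)$, with $r=\rho_1-\rho_2$ and $D=C_1-C_2$. Let $Z$ be the closure of $\{t\ge0,\ h\neq0\}$. We suppose that $\mathcal O_1=\mathcal O_2$ and that $Z$ meets $Q_T$, and we look for a contradiction.

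\subsection{Two waves with the same past}

Choose $y_0\in\omega$ and $\varepsilon>0$ such that $\Psi=\T_1(\cdot\,;y_0)+\varepsilon t$ is smaller than $T$ at some point of $Z$. Since the speeds are bounded, $\Psi$ attains its minimum on $Z$ at a point $q_0=(t_0,x_0)$. We have $q_0\in Q_T$ and $x_0\notin\omega$, and $t_0>0$ in case (ii). The media coincide in
$$U=\{t\ge0,\ \Psi<\Psi(q_0)\}.$$
A causal curve in $\{t\ge0\}$ which ends in $U$ is contained in $U$.

Let $(s_1,y_1)$, with $y_1\in\omega$, be an interior point of a fastest ray from $q_0$ to $y_0$. By Lemma~\ref{lem:regular}, the function
$$\psi(q)=\T_1\big((\T_1(q;y_1),y_1);y_0\big)+\varepsilon t-\Psi(q_0)$$
is smooth near $q_0$. It satisfies $\psi\ge\Psi-\Psi(q_0)$ and $\psi(q_0)=0$. By \eqref{eq:eik},
\begin{equation}\label{eq:psi}
\partial_t\psi=H_1(q,\nabla\psi)+\varepsilon,\qquad\nabla\psi\neq0 .
\end{equation}
Thus, near $q_0$, the set $\{t\ge0,\ \psi<0\}$ is contained in $U$ and has $q_0$ in its closure. So $m_1(q_0)=m_2(q_0)$, and near $q_0$ the function $\psi$ increases at a positive rate along the causal curves of both media.

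\begin{lemma}\label{lem:data}
Let $F\in L^2$ have compact support in $(0,T)\times\omega$. Then $G_1^-F$ and $G_2^-F$ have the same Cauchy data at $t=0$, and they coincide in $U$. Moreover, if $q\in U\cup\{t=0\}$, $y\in\omega$ and $\T_1(q;y)<T$, then $\T_2(q;y)\ge\T_1(q;y)$.
\end{lemma}

\begin{proof}
With $z=G_j^-F$, Green's formula gives
$$\int\mathcal O_j(u_0,\pi_0)\cdot F=\int_{t=0}\big(\pi_0\cdot z-u_0\cdot\rho_j\partial_tz\big).$$
This proves the first claim. The second follows from the finite speed of propagation.

Suppose that $\T_2(q;y)<\T_1(q;y)$. By Lemma~\ref{lem:regular} and continuity, we may move $y$ slightly so that it becomes regular for $q$ in the medium $m_2$. We apply Theorem~\ref{th:front} to $m_2$, with $s=\T_2(q;y)$. On the time slice through $q$, the function $G_2^-F^s$ does not vanish identically in any neighborhood of $q$. On the other hand, the media coincide in $\R\times\omega$, so property (a) shows that $G_1^-F^s$ is supported in $\{\T_1(\cdot\,;y)\le s\}$. Hence $G_1^-F^s$ vanishes near $q$, which contradicts the first two claims.
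\end{proof}

We call $y\in\omega$ \emph{admissible} if it is regular for $q_0$ in the medium $m_1$ and $\T_1(q_0;y)<T$. By Lemma~\ref{lem:regular}, the directions of $\nabla\T_1(q_0;y)$, for admissible $y$, contain an open subset of $\mathbb S^2$.

\begin{lemma}\label{lem:pair}
Let $y$ be admissible and $S_1=\T_1(\cdot\,;y)$. In a neighborhood of $q_0$ in $\{t\ge0\}$, and for $s$ in a compact interval $I$ centered at $S_1(q_0)$, there are a smooth function $S_2$ and solutions $v_j^s$ of $P_jv_j^s=0$, smooth in $(s,q)$, with the following properties.
\begin{enumerate}
\item[(a)] The differences $\theta=S_1-S_2$, $w^s=v_1^s-v_2^s$ and $\pi^s=\rho_1\partial_tv_1^s-\rho_2\partial_tv_2^s$ vanish on $\{\psi<0\}$ and on $\{t=0\}$.
\item[(b)] At $s=S_j(q)$ we have $v_j^s=0$, $a_j:=\partial_sv_j^s\neq0$, and $p_j(dS_j)a_j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t_0=0$, we set $t_*=0$. Otherwise we take $t_*\in(0,t_0)$ close to $t_0$. Let $F^s,W^s$ be given by Theorem~\ref{th:front} for $m_1$, and set $u_j^s=G_j^-F^s$. Let $v_j^s$ be the solution of $P_jv=0$ with Cauchy data $(W^s,\rho_1\partial_tW^s)$ at $t=t_*$. Let $S_2$ solve $\partial_tS_2=H_2(q,\nabla S_2)$ with $S_2=S_1$ at $t=t_*$. If $t_0-t_*$ is small, $S_2$ is smooth near all the causal curves from $\{t=t_*\}$ to $q_0$. Property (a) follows from the finite speed of propagation, and from the method of characteristics for $\theta$.

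We claim that, near $q_0$,
\begin{equation}\label{eq:claim}
u_j^s=v_j^s\,\one_{S_j<s}\qquad\text{almost everywhere.}
\end{equation}
Let $q$ be close to $q_0$, and let $K$ be the compact set of points of $\{t=t_*\}$ joined to $q$ by a causal curve of $m_j$. If $t_*>0$, then $K\subset\{\psi<0\}\subset U$. In either case, Lemma~\ref{lem:data} shows that $u_1^s$ and $u_2^s$ have the same Cauchy data near $K$.

If $S_j(q)<s$, then $S_1<s$ on $K$. So $u_j^s$ and $v_j^s$ have the same Cauchy data near $K$, and they coincide near $q$.

If $S_j(q)>s$, let $q'\in K$ be the foot of the characteristic of $S_j$ through $q$. By Lemma~\ref{lem:data},
$$\T_j(q;y)\ge\T_j(q';y)\ge S_1(q')=S_j(q)>s .$$
By Theorem~\ref{th:front}(a), $u_j^s$ is supported in $\{\T_j(\cdot\,;y)\le s\}$, so it vanishes near $q$. This proves \eqref{eq:claim}.

Since $u_j^s\in H^1_{\rm loc}$, \eqref{eq:claim} implies that $v_j^s=0$ where $S_j=s$. Since $P_ju_j^s=0$ near $q_0$, \eqref{eq:jump} gives $p_j(dS_j)a_j=0$. Finally $a_1(q_0)\ne0$ by Theorem~\ref{th:front}(b), and $a_2(q_0)=a_1(q_0)$ by (a) and continuity.
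\end{proof}

\subsection{A Carleman estimate for the differences}

Below we shall select finitely many admissible points $y_l$, each with its own pair of waves. We define
$$\E(q)=|h(q)|+\sum_l\ \sup_{s\in I_l}\ \sum_{n=0}^2\big(|\partial_s^nw_l^s(q)|+|\partial\partial_s^nw_l^s(q)|\big).$$
By \eqref{eq:psi}, the weight $\varphi=-\psi-|q-q_0|^2$ satisfies \eqref{eq:weight} for $m_1$. Let $\chi$ be a nonnegative cutoff with small support, equal to $1$ near $q_0$. There is $\varepsilon_0>0$ such that $\varphi\le-\varepsilon_0$ on $\supp\partial\chi\cap\{\psi\ge0\}$. All the differences vanish where $\psi<0$. Hence every term which contains a derivative of $\chi$ is $O(e^{-\tau\varepsilon_0})$ in the norm $\|\cdot\|_\tau$.

Each pair of waves satisfies
$$\rho_1\partial_tw^s=\pi^s-r\,\partial_tv_2^s,\qquad \partial_t\pi^s=\dv(C_1\nabla w^s)+\dv(D\nabla v_2^s).$$
Differentiating these equations in $s$ puts no further derivative on $h$. We apply Theorem~\ref{th:carleman} to $\chi\partial_s^nw^s$ and $\chi\partial_s^n\pi^s$ for $n\le3$, and integrate the squares over $s$. The embedding $H^1(I_l)\subset L^\infty(I_l)$ and Lemma~\ref{lem:first} then give
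\begin{equation}\label{eq:upper}
\|\chi\E\|_\tau\le C_0\tau^{-1}\|\nabla(\chi h)\|_\tau+C_0e^{-\tau\varepsilon_0}.
\end{equation}

\subsection{Bounding parameters by values on the fronts}

The aim of this step is to choose the points $y_l$ so that
\begin{equation}\label{eq:lower}
\|\nabla(\chi h)\|_\tau\le C_0\|\chi\E\|_\tau+C_0e^{-\tau\varepsilon_0}.
\end{equation}
We write $f\simeq g$ when $|f-g|\le C_0\E$ near $q_0$. Consider one pair of waves, and set $b_j=\partial_s^2v_j^s$ at $s=S_j$. We have $v_2^{S_2}-v_2^{S_1}=w^{S_1}$ and $a_2\neq0$, so $\theta\simeq0$. Consequently $a_1\simeq a_2$ and $b_1\simeq b_2$. The identities
$$\partial v_j^s=-a_j\,\partial S_j,\qquad \partial a_j=\partial\partial_sv_j^s+b_j\,\partial S_j\qquad\text{at }s=S_j$$
then show that $\partial\theta\simeq0$ and $\partial a_1\simeq\partial a_2$.

By Lemma~\ref{lem:pair}(b), and by \eqref{eq:prog} applied to the Taylor expansion of $v_j^s$ at $s=S_j$,
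$$\partial_\gamma\big(p_j(dS_j)a_j\big)=0,\qquad \mathcal L_ja_j=p_j(dS_j)b_j .$$
We expand these relations and subtract them for $j=1,2$. The only factors whose differences are not bounded by $\E$ are $\partial m_j$ and $\partial^2S_j$. From now on we drop the index $1$, and we set $\xi=dS_1$ and $e=a_1/|a_1|$. We obtain
\begin{align}
(\partial_\gamma h)(\xi,\xi)e+\dot p(\xi)[d\partial_\gamma\theta]e&\simeq0,\qquad\gamma=0,\dots,3,\label{eq:I}\\
(\partial_\alpha h^{\alpha\beta})\xi_\beta e+(\partial_\alpha\partial_\beta\theta)\,m^{\alpha\beta}e&\simeq0 .\label{eq:II}
\end{align}
It remains to eliminate the second derivatives of $\theta$.

\paragraph{Isotropic media.}
Write $\xi=\kappa(c,\nu)$, with $|\nu|=1$ and $\rho c^2=\lambda+2\mu$. Up to a sign, $e=\nu$. Let $\ell$ and $d$ be the differences of $\lambda$ and of $\lambda+2\mu$. Decomposing $\eta'=\eta_\nu\nu+\eta^\perp$, we compute
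\begin{align*}
h(\eta,\xi)\nu&=\kappa\big[(c\,r\eta_0-d\,\eta_\nu)\nu-\ell\,\eta^\perp\big],\\
\dot p(\xi)[\eta]\nu&=\kappa\big[2\rho c(\eta_0-c\eta_\nu)\nu-(\lambda+\mu)\eta^\perp\big],\\
p(\eta)\nu&=\big[\rho(\eta_0^2-c^2\eta_\nu^2)-\mu|\eta^\perp|^2\big]\nu-(\lambda+\mu)\eta_\nu\eta^\perp .
\end{align*}
In the following relations, $c$ and $\nu$ are frozen at the point under consideration. Since $\lambda+\mu>0$, the part of \eqref{eq:I} orthogonal to $\nu$ gives $\nabla^\perp\partial_\gamma\theta\simeq0$ for all $\gamma$. Its part along $\nu$ gives
\begin{equation}\label{eq:par}
\kappa\,\partial_\gamma(c^2r-d)+2\rho c\,(\partial_t-c\partial_\nu)\partial_\gamma\theta\simeq0 .
\end{equation}
The two parts of \eqref{eq:II} then reduce to
$$\nabla^\perp\ell\simeq0,\qquad \kappa(c\,\partial_tr-\partial_\nu d)+\rho(\partial_t^2-c^2\partial_\nu^2)\theta\simeq0 .$$
We use \eqref{eq:par} first with $\partial_\gamma$ orthogonal to $\nu$. We then use it with $\partial_\gamma$ replaced by $\partial_t+c\partial_\nu$, in order to remove $\theta$ from the last relation. The result is
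\begin{equation}\label{eq:iso}
\nabla^\perp\ell\simeq0,\qquad\nabla^\perp(c^2r-d)\simeq0,\qquad(\partial_t-c\partial_\nu)(c^2r+d)\simeq0 .
\end{equation}
Choose four admissible points whose directions $\nu_l$ are affinely independent at $q_0$. Then the vectors $(1,-c\nu_l)$ form a basis of $\R^4$, and the planes $\nu_l^\perp$ span $\R^3$. Hence \eqref{eq:iso} gives $\nabla h\simeq0$, and \eqref{eq:lower} follows.

\paragraph{Anisotropic media.}
We write \eqref{eq:I}--\eqref{eq:II} as $\A(\partial)h+\B(\partial)\theta\simeq0$, where
$$\A(\eta)h=\big(\eta\otimes h(\xi,\xi)e,\ h(\eta,\xi)e\big),\qquad \B(\eta)=\big(\eta\otimes\dot p(\xi)[\eta]e,\ p(\eta)e\big).$$
The rank condition now takes the following form.

\begin{lemma}\label{lem:rank}
Assume that $C(q_0)$ is nondegenerate. There are finitely many admissible points $y_l$, and matrices $K_l(q,\zeta,\tau)$, such that, with $\eta=\zeta+i\tau\,d\varphi(q)$,
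\begin{equation}\label{eq:rank}
K_l\,\B_l(\eta)=0,\qquad\sum_lK_l\,\A_l(\eta)h=\eta'\otimes h
\end{equation}
for every complex pair $h=(r,D)$ in which $D$ has the symmetries of a stiffness tensor. The $K_l$ are smooth for $q$ near $q_0$ and $(\zeta,\tau)\in(\R^4\times[0,\infty))\setminus\{0\}$, and are homogeneous of degree $0$ in $(\zeta,\tau)$.
\end{lemma}

\begin{proof}
By a partition of unity, it suffices to construct the $K_l$ near $q_0$ and near a given unit vector $(\zeta,\tau)$. We freeze all coefficients at $q_0$.

We first draw some consequences of irreducibility. For generic real $k$, the matrix $\Gamma(k)$ has three distinct eigenvalues. Each unit eigenvector $e$ corresponds to two roots $\xi=(\pm\xi_0,k)$ of $\det p$, and is proportional to a column of the cofactor matrix of $p(\xi)$. A nonempty open piece of the real cone $\{\xi_0=H(k)\}$ is Zariski dense in $\{\det p=0\}$. So a polynomial identity in $(\xi,e)$, homogeneous in $e$, which holds for the admissible points holds at all six roots. If it does not hold identically, it fails at all six roots for generic $k$. Next, a constant matrix which commutes with every $\Gamma(k)$ is scalar, since a proper eigenspace would split $\det p$. Hence, for generic $k$, no eigenvector of $\Gamma(k)$ is an eigenvector of a given nonscalar matrix.

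We also note that $D=0$ if $D(k,k)=0$ for all $k$. Indeed, $D_{ijab}$ is then symmetric in $(i,j)$ and antisymmetric in $(j,b)$.

\emph{Case $\eta'\ne0$.} Suppose that $\A(\eta)h$ and $\B(\eta)$ are linearly dependent for all admissible points. We show that $h=0$. Since $\Gamma(\eta')$ is not scalar, $e$ and $\Gamma(\eta')e$ are independent for generic $k$. In particular $\B(\eta)\ne0$. So at each of the six roots there is a number $\alpha$ such that
\begin{align}
(r\xi_0^2-D(k,k))e&=\alpha\big(2\rho\xi_0\eta_0-\dot\Gamma(k)[\eta']\big)e,\label{eq:s1}\\
(r\eta_0\xi_0-D(\eta',k))e&=\alpha\big(\rho\eta_0^2-\Gamma(\eta')\big)e .\label{eq:s2}
\end{align}
Comparing \eqref{eq:s2} for $\xi_0$ and $-\xi_0$, we find that $r\eta_0=0$ and that $\alpha$ is the same for both roots. Then \eqref{eq:s1} gives $\alpha\eta_0=0$. If $\eta_0\neq0$, it follows that $r=0$ and $D(k,k)=0$, so that $h=0$.

If $\eta_0=0$, then $\tau=0$, $\eta'$ is real, and we may take $h$ real. Set $N(k)=\Gamma(\eta')^{-1}D(\eta',k)$. By \eqref{eq:s2}, $N(k)e=\alpha e$. Thus $N(k)$ is symmetric and commutes with $\Gamma(k)$. By \eqref{eq:s1},
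\begin{equation}\label{eq:s3}
D(k,k)-(r/\rho)\Gamma(k)=\dot\Gamma(k)[\eta']\,N(k).
\end{equation}
The left side is symmetric, so $N(k)$ also commutes with $\dot\Gamma(k)[\eta']$. In the identity $[\Gamma(k+s\eta'),N(k+s\eta')]=0$, the coefficient of $s$ now gives $[\Gamma(k),N(\eta')]=0$. Hence $N(\eta')$ is scalar, and the coefficient of $s^2$ gives $[\Gamma(\eta'),N(k)]=0$.

Let $e_*$ be an eigenvector for the largest eigenvalue of $\Gamma(\eta')$. As this eigenvalue is simple, $N(k)e_*=(X\cdot k)e_*$ for some vector $X$. For generic $k$ none of the eigenvectors $e$ is orthogonal to $e_*$, so $N(k)=(X\cdot k)I$. The symmetry of $D$ in its last two indices means that $N(k)k'=N(k')k$, and this forces $X=0$. Then $D(\eta',\cdot)=0$, and \eqref{eq:s3} at $k=\eta'$ gives $r=0$. By \eqref{eq:s3} again, $D=0$.

Since $h$ ranges over a space of finite dimension, we can now choose finitely many admissible points for which the map
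$$(h,(\alpha_l)_l)\longmapsto\big(\A_l(\eta)h+\alpha_l\B_l(\eta)\big)_l$$
is injective. It has a smooth left inverse near the given point. The component $h$ of this left inverse, tensored with $\eta'$, provides the $K_l$.

\emph{Case $\eta'=0$.} Here $\tau=0$ and $\eta_0\neq0$. The above map is no longer injective, because of the changes of the time variable. For $\eta$ near the given point, we write
$$h=(0,\tilde D)+\beta\,(\rho,-C),\qquad Y=\beta\eta'/\eta_0 .$$
Using $\Gamma(k)e=\rho\xi_0^2e$, we find that $\A(\eta)h=\tilde\A(\eta)(\tilde D,Y)+(\beta\xi_0/\eta_0)\B(\eta)$, where
$$\tilde\A(\eta)(\tilde D,Y)=\Big(\eta\otimes\big(\xi_0\dot\Gamma(k)[Y]-\tilde D(k,k)\big)e,\ \big(\eta_0C(Y,k)+\xi_0C(\eta',Y)-\tilde D(\eta',k)\big)e\Big).$$
We regard $Y\in\mathbb C^3$ as a free variable. At $\eta'=0$ we have $\B(\eta)\neq0$, and the relation $\tilde\A(\eta)(\tilde D,Y)=\alpha\B(\eta)$ reads
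$$\big(\xi_0\dot\Gamma(k)[Y]-\tilde D(k,k)\big)e=2\alpha\rho\xi_0\eta_0e,\qquad C(Y,k)e=\alpha\rho\eta_0e .$$
If it holds for all admissible points, it holds at the six roots. The second equation shows that $\alpha$ is even in $\xi_0$. The even part of the first gives $\tilde D=0$, and its odd part gives $[\dot\Gamma(k)[Y],\Gamma(k)]=0$. Replacing $k$ by $k+sY$ and taking the coefficient of $s$, we get $[\Gamma(Y),\Gamma(k)]=0$. So $\Gamma(Y)$ is scalar, and $Y=0$.

As before, a smooth left inverse near the given point annihilates the $\B_l$ and recovers $(\tilde D,Y)$. It therefore recovers
$$\eta'\otimes h=\eta'\otimes(0,\tilde D)+\eta_0Y\otimes(\rho,-C).\qedhere$$
\end{proof}

In case (ii) we have $t_0>0$, so we may take $\chi$ supported in $\{t>0\}$. After conjugation by $e^{\tau\varphi}$, the principal symbol of $\partial$ is $i\eta$. We cut off the $K_l$ in $q$ and quantize them in the pseudodifferential calculus with large parameter \cite[Chapter 2]{LLR}. The resulting operators are bounded on $L^2$, uniformly in $\tau$. In a composition, the principal symbols multiply, and the remainder is one order lower in $(\partial,\tau)$. Thus \eqref{eq:rank} yields
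\begin{align*}
\|\nabla(\chi h)\|_\tau\le{}& C_0\sum_l\|\A_l(\partial)(\chi h)+\B_l(\partial)(\chi\theta_l)\|_\tau\\
&+C_0\|\chi h\|_\tau+C_0\sum_l\big(\|\partial(\chi\theta_l)\|_\tau+\tau\|\chi\theta_l\|_\tau\big).
\end{align*}
By Lemma~\ref{lem:first}, $\tau\|\chi\theta_l\|_\tau\le C_0\|\partial(\chi\theta_l)\|_\tau$. Since $h$, $\partial\theta_l$ and $\A_l(\partial)h+\B_l(\partial)\theta_l$ are all bounded by $C_0\E$, we obtain \eqref{eq:lower}.

\subsection{End of the proofs of Theorem \ref{th:main} and Corollary \ref{cor:DN}}

We insert \eqref{eq:upper} in \eqref{eq:lower} and take $\tau$ large. With Lemma~\ref{lem:first}, this gives
$$\|\chi h\|_\tau\le C_0\|\nabla(\chi h)\|_\tau\le C_0e^{-\tau\varepsilon_0}.$$
Letting $\tau\to\infty$, we see that $\chi h=0$ in $\{t\ge0,\ \varphi>-\varepsilon_0\}$. Since $\varphi(q_0)=0$, this contradicts $q_0\in Z$. Hence $m_1=m_2$ in $Q_T$. When $T=\infty$, the lower bound on the speed gives $Q_T=\{t\ge0\}$. Theorem~\ref{th:main} is proved.

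\vskip .3cm
We turn to the corollary. Let $F'$ be smooth with compact support in $\R\times\omega$. We replace $G_1^+F'$ inside $\Omega$ by the solution for $m_2$ with the same Dirichlet data. Since $\Lambda_1=\Lambda_2$, the tractions match, and the resulting function is $G_2^+F'$ for $t<T$. Thus $G_1^+F'=G_2^+F'$ in $(-\infty,T)\times\omega$.

Now let $F$ be smooth with compact support in $(0,T)\times\omega$. Since $G_j^-$ is the transpose of $G_j^+$, the function $z=G_1^-F-G_2^-F$ vanishes in $\R\times\omega$. For $t\le0$ it solves the homogeneous system of the common time-independent medium. This system has the unique continuation property across smooth noncharacteristic hypersurfaces, by \cite{EINT} in the isotropic case and by Holmgren's theorem in the analytic case.

For small $\varepsilon>0$, the level sets of $x_1-\varepsilon\sqrt{1+(t-t')^2}$ are noncharacteristic. If $t'\ll0$ and $z(t',\cdot)\not\equiv0$, this function attains its maximum on $\supp z\cap\{t\le0\}$ at a negative time. This contradicts unique continuation. Hence $z=0$ for $t\ll0$, and therefore for $t\le0$. Green's formula, as in Lemma~\ref{lem:data}, gives $\mathcal O_1=\mathcal O_2$, and Theorem~\ref{th:main} applies. \qed

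\section{Conclusion}

Measurements in a small open set determine a smooth time-dependent elastic medium in the whole region which the fastest wave connects to this set, with no condition on the geometry of the rays. This holds for all isotropic media, and for nondegenerate anisotropic media known near the initial time. The data are either the responses to all initial states, or the Dirichlet-to-Neumann map of a medium which is known in the past and outside the domain. We have not treated stability, nor degenerate anisotropic classes such as transverse isotropy.

\begin{thebibliography}{99}\small

\bibitem{AJ} A.~B. Aazami and M.~A. Javaloyes. Penrose's singularity theorem in a Finsler spacetime. \emph{Class. Quantum Grav.} 33 (2016), 025003.

\bibitem{AFO} S. Alexakis, A. Feizmohammadi and L. Oksanen. Lorentzian Calder\'on problem under curvature bounds. \emph{Invent. Math.} 229 (2022), 87--138.

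\bibitem{BTX} E. Bonnetier, F. Triki and Q. Xue. An inverse problem for an electroseismic model describing the coupling phenomenon of electromagnetic and seismic waves. arXiv preprint, 2018.

\bibitem{BK} A.~L. Bukhgeim and M.~V. Klibanov. Global uniqueness of a class of multidimensional inverse problems. \emph{Soviet Math. Dokl.} 24 (1981), 244--247.

\bibitem{CNO} C.~I. C\^arstea, G. Nakamura and L. Oksanen. Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain. \emph{Trans. Amer. Math. Soc.} 373 (2020).

\bibitem{HILV} M.~V. de Hoop, J. Ilmavirta, M. Lassas and A. V\'arilly-Alvarado. Reconstruction of generic anisotropic stiffness tensors from partial data around one polarization. arXiv:2307.03312.

\bibitem{EINT} M. Eller, V. Isakov, G. Nakamura and D. Tataru. Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems. \emph{Stud. Math. Appl.} 31, North-Holland, 2002, 329--349.

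\bibitem{Es} G. Eskin. Inverse hyperbolic problems with time-dependent coefficients. \emph{Comm. Partial Differential Equations} 32 (2007), 1737--1758.

\bibitem{FO} S. Filippas and L. Oksanen. Stability for a formally determined Lorentzian inverse problem. arXiv:2610.10413.

\bibitem{IIY} O. Imanuvilov, V. Isakov and M. Yamamoto. An inverse problem for the dynamical Lam\'e system with two sets of boundary data. \emph{Comm. Pure Appl. Math.} 56 (2003), 1366--1382.

\bibitem{JS} M.~A. Javaloyes and M. S\'anchez. On the definition and examples of cones and Finsler spacetimes. \emph{RACSAM} 114 (2020), 30.

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch. Hyperbolic domains of determinacy and Hamilton--Jacobi equations. \emph{J. Hyperbolic Differ. Equ.} 2 (2005), 713--744.

\bibitem{KRS} V.~P. Krishnan, Rakesh and S. Senapati. Stability for a formally determined inverse problem for a hyperbolic PDE with space and time dependent coefficients. \emph{SIAM J. Math. Anal.} 53 (2021).

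\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann. Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations. \emph{Invent. Math.} 212 (2018), 781--857.

\bibitem{LMOSZ} M. Lassas, S. Ma, L. Oksanen, M. Salo and J. Zhai. Determination of an anisotropic perturbation in elastic inverse scattering. arXiv:2604.27390.

\bibitem{LLR} J. Le Rousseau, G. Lebeau and L. Robbiano. \emph{Elliptic Carleman Estimates and Applications to Stabilization and Controllability, Volume I}. Birkh\"auser, 2022.

\bibitem{Mi} E. Minguzzi. Raychaudhuri equation and singularity theorems in Finsler spacetimes. \emph{Class. Quantum Grav.} 32 (2015), 185008.

\bibitem{ORS1} L. Oksanen, Rakesh and M. Salo. Rigidity in the Lorentzian Calder\'on problem with formally determined data. arXiv:2409.18604.

\bibitem{ORS3} L. Oksanen, Rakesh and M. Salo. Fixed angle inverse scattering with non-constant velocity. Preprint.

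\bibitem{ORS2} L. Oksanen, Rakesh and M. Salo. Semiglobal uniqueness for the Lorentzian Calder\'on problem. arXiv:2608.13116.

\bibitem{ON} B. O'Neill. \emph{Semi-Riemannian Geometry}. Academic Press, 1983.

\bibitem{OAI} OpenAI. Global uniqueness for the smooth isotropic elasticity inverse problem. Preprint, github.com/openai/math, 2026.

\bibitem{Ra1} L. Rachele. An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior. \emph{J. Differential Equations} 162 (2000), 300--325.

\bibitem{Ra2} L. Rachele. Uniqueness of the density in an inverse problem for isotropic elastodynamics. \emph{Trans. Amer. Math. Soc.} 355 (2003), 4781--4806.

\bibitem{RS} Rakesh and M. Salo. The fixed angle scattering problem and wave equation inverse problems with two measurements. \emph{Inverse Problems} 36 (2020), 035005.

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy. Local recovery of the compressional and shear speeds from the hyperbolic DN map. \emph{Inverse Problems} 34 (2018), 014003.

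\bibitem{Zh} J. Zhai. Determination of the density in the linear elastic wave equation. Preprint.

\end{thebibliography}

\end{document}
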